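# Venkatesh's rationality conjecture and base change Bianchi forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A/\mathbb Q$ be an elliptic curve, and let $K$ be an imaginary quadratic field by which $A$ does not have complex multiplication. The base change of $A$ contributes to the cohomology of Bianchi threefolds in degrees 1 and 2, and Venkatesh's derived Hecke operators map the first degree to the second. We show that, up to bounded torsion, the operator at a prime $\mathfrak q$ is given by intersecting one fixed class in $\mathrm{CH}^2(A_K\times A_K,1)$ with the graph of Frobenius at $\mathfrak q$. This class is integral and has non-zero Beilinson regulator.

We deduce Venkatesh's rationality conjecture for these forms. The proof compares closed geodesics on Bianchi threefolds with fixed points of Frobenius on modular curves.

## 1. Introduction

Let $A/\mathbb Q$ be an elliptic curve and $K$ an imaginary quadratic field. We assume throughout that $A$ does not have complex multiplication by $K$, so that its base change $\Pi$ to $\mathrm{PGL}_2(\mathbb A_K)$ is cuspidal. Our main result computes the derived Hecke operators on the cohomology of $\Pi$ in terms of a motivic cohomology class. We then deduce Venkatesh's rationality conjecture for $\Pi$.

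### 1.1. Derived Hecke operators and motivic classes

Let $Y_U$ be the Bianchi orbifold of level $U\subset \mathrm{PGL}_2(\mathbb A_{K,f})$. The eigenvalues of $\Pi$ occur in degrees 1 and 2. There is a Hecke-equivariant isomorphism
$$\iota\colon H^1(Y_U,\mathbb Q)_\Pi\to H^2(Y_U,\mathbb Q)_\Pi,$$
compatible with change of level and unique up to $\mathbb Q^\times$. We fix one.

Let $\mathfrak q$ be a prime of $K$ not dividing the level, with residue field $k_{\mathfrak q}$, and let $\varpi_1,\varpi_2\colon Y_0(\mathfrak q)\to Y_U$ be the degeneracy maps. The character $\left(\begin{smallmatrix}a&b\\ c&d\end{smallmatrix}\right)\mapsto a/d \bmod \mathfrak q$ defines the *Shimura class* $\mathfrak S_{\mathfrak q}\in H^1(Y_0(\mathfrak q),k_{\mathfrak q}^\times)$. Venkatesh's *derived Hecke operator* [Ven, §1.4] is
$$\mathbb T_{\mathfrak q}\colon H^1(Y_U,\mathbb Z)\to H^2(Y_U,k_{\mathfrak q}^\times),\qquad \alpha\mapsto \varpi_{2*}(\varpi_1^*\alpha\cup\mathfrak S_{\mathfrak q}).$$

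To treat all primes at once, we use the $\mathbb Q$-vector space
$$\mathbf F=\mathbb Q\otimes\prod_{\mathfrak q}k_{\mathfrak q}^\times .$$
A family is zero in $\mathbf F$ exactly when one non-zero integer kills all of its members. In particular, finitely many primes may be ignored. The $\mathbb T_{\mathfrak q}$ assemble into a map $\mathbb T\colon H^1(Y_U,\mathbb Q)\to H^2(Y_U,\mathbb Q)\otimes\mathbf F$.

On the motivic side, let $\mathrm{Ad}$ be the rank three summand of $h^1(A_K)\otimes h^1(A_K)(1)$, and let
$$\mathbb L\subset H^1_{\mathcal M}(\mathrm{Ad}(1))\subset \mathrm{CH}^2(A_K\times A_K,1)_{\mathbb Q}$$
be the subspace of integral classes in the sense of Scholl [Sch]. A class $c\in\mathbb L$ is represented by curves carrying rational functions. Reducing modulo $\mathfrak q$ and evaluating the functions on the graph of Frobenius gives an element $\mathrm{red}(c)\in\mathbf F$. We also have a component $r(c)\in\mathbb C$ of the Beilinson regulator. Both are defined in §2.

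**Theorem A.** *There is a class $c\in\mathbb L$ with $r(c)\ne0$ such that, for every $U$ and every $\alpha\in H^1(Y_U,\mathbb Q)_\Pi$,*
$$\mathbb T\alpha=\iota(\alpha)\otimes\mathrm{red}(c).$$

The theorem is unconditional. It places no restriction on the conductor of $A$ or the discriminant of $K$, and it covers both split and inert primes $\mathfrak q$.

The proof rests on two intersection formulae. Each is a product over imaginary quadratic numbers $\lambda$.

- The *automorphic* formula (Theorem 4.1) intersects two totally geodesic surfaces in $Y_0(\mathfrak q)$ and evaluates $\mathfrak S_{\mathfrak q}$ on the resulting closed geodesics. This expresses $\mathbb T_{\mathfrak q}$ through reductions of real quadratic units $\epsilon_\lambda$.
- The *motivic* formula (Theorem 5.1) builds $c$ from a Siegel unit and evaluates that unit at fixed points of Frobenius. This expresses $\mathrm{red}(c)$ through reductions of norms $u_\lambda$ of elliptic units.

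The units $\epsilon_\lambda$ and $u_\lambda$ lie in a common group of rank one, so they can be compared by their complex absolute values. These are products of local orbital integrals, which we match in §3. In §6 we show that the resulting identity has non-zero coefficients.

**Remark 1.1.** Several of the tools are known. Darmon–Harris–Rotger–Venkatesh [DHRV] obtain real quadratic units by evaluating the Shimura class on closed geodesics of a modular curve. Our motivic classes are of the type introduced by Beilinson [Bei, §6] and Flach [Fla]. The two families of orbital integrals come from a relative trace formula of Jacquet–Lai type [JL] and from the Jacquet–Zagier trace formula [Zag, JZ]. The surfaces are special cycles as in [KuM], and the count of fixed points by CM liftings goes back to Deuring, Eichler and Ihara. What is new is the comparison of the two intersection problems.

### 1.2. Application to Venkatesh's conjecture

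Let $p$ be an odd prime and $\rho=T_pA$. For a homomorphism $a\colon k_{\mathfrak q}^\times\to\mathbb Z/p^n$, put $\mathbb T_{\mathfrak q,a}=a\circ\mathbb T_{\mathfrak q}$. Venkatesh [Ven, §1.5] attaches to $(\mathfrak q,a)$ a functional $[\mathfrak q,a]$ on classes in $H^1(K,\mathrm{Ad}^*\rho(1))$ unramified at $\mathfrak q$. One restricts to $\mathfrak q$ and contracts with $2\rho(\mathrm{Frob}_{\mathfrak q})-\operatorname{tr}\rho(\mathrm{Frob}_{\mathfrak q})$. This gives an element of $k_{\mathfrak q}^\times\otimes\mathbb Z_p$, to which one applies $a$.

His *reciprocity law* says that $\mathbb T_{\mathfrak q,a}$ depends only on $[\mathfrak q,a]$. He proves a variant for Taylor–Wiles primes, under hypotheses on Galois representations, and expects the restrictions on $\mathfrak q$ to be unnecessary. For $\Pi$ we obtain the following explicit form.

**Corollary B.** *Let $\alpha\in H^1(Y_U,\mathbb Z)$ have image in the $\Pi$-part. There are an integer $m\ge1$, a class $\beta\in H^2(Y_U,\mathbb Z)$ with image in $\mathbb Q^\times\iota(\alpha)$, and a cycle $\tilde c$ with class in $\mathbb Q^\times c$, such that*
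$$m\,\mathbb T_{\mathfrak q,a}\,\alpha=[\mathfrak q,a](\tilde c_p)\cdot\beta\quad\text{in }H^2(Y_U,\mathbb Z/p^n)$$
*for all odd $p$, all $n$, all $\mathfrak q\nmid mp$ and all $a$. Here $\tilde c_p$ is the étale realisation of $\tilde c$.*

Now let $\mathsf V$ be the $\mathbb Z_p$-dual of the Selmer group $H^1_f(\mathrm{Ad}^*\rho(1))$. The setting of the conjecture [Ven, §1.3] is that the étale regulator maps $\mathbb L$ into $H^1_f\otimes\mathbb Q$, and that $\mathsf V$ acts on the $\Pi$-part of the $p$-adic cohomology through the reciprocity law:

> (†) For every $v\in\mathsf V$ and $n\ge1$, one can write $v\equiv\sum_i[\mathfrak q_i,a_i] \pmod{p^n}$ so that $v$ acts modulo $p^n$ as $\sum_i\mathbb T_{\mathfrak q_i,a_i}$.

The *rationality conjecture* says that elements of $\mathsf V\otimes\mathbb Q$ which take rational values on $\mathbb L$ preserve rational cohomology.

**Corollary C.** *Venkatesh's rationality conjecture holds for $\Pi$. More precisely, any action satisfying (†) is given by $v\cdot\alpha=b\,v(c_p)\,\iota(\alpha)$ for a constant $b\in\mathbb Q^\times$.*

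**Remark 1.2.** Venkatesh verified his conjecture for tori, and treated a variant for the trivial representation (see also [Sah]). Evidence for its archimedean analogue is given in [PV]. The analogue in coherent cohomology [HV] has been proved for dihedral forms of weight one [DHRV, Zha]. Related actions of Selmer groups are constructed in [GV, HT, KR, Mol]; these works do not prove rationality for cusp forms. We know of no earlier case of the conjecture for a cusp form in singular cohomology with positive defect.

**Remark 1.3.** We do not prove that $\dim\mathbb L=1$ or that $c_p\neq0$, and we need neither statement. By Corollary C, an action satisfying (†) is free if and only if $c_p\ne0$. Our method does not apply to Bianchi forms that are not base changes.

## 2. Bianchi cohomology and motivic cohomology

We use the following notation.

- $K=\mathbb Q(\sqrt D)\subset\overline{\mathbb Q}\subset\mathbb C$ has discriminant $D$ and quadratic idele class character $\chi$. The finite part of $\chi$ restricts to the sign character on $\mathbb Q^\times$.
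- From now until §7, $v$ denotes a rational prime. We put $K_v=K\otimes\mathbb Q_v$ and $\mathcal O_v=\mathcal O_K\otimes\mathbb Z_v$.
- For each $\mathfrak q$, we write $q$ for the prime below it, and fix a place $\mathfrak Q$ of $\overline{\mathbb Q}$ above it.
- $\pi$ is the automorphic representation of $\mathrm{PGL}_2(\mathbb A)$ attached to $A$ [BCDT], with Hecke eigenvalues $a_v$. Our assumption says that $\pi\not\cong\pi\otimes\chi$. Hence $a_\ell\ne0$ for infinitely many inert primes $\ell$.
- $G=\mathrm{PGL}_{2/K}$, $G_f=G(\mathbb A_{K,f})$ and $H=\mathrm{PGL}_{2/\mathbb Q}$. We put $H^i_c(Y,\mathbb Q)=\varinjlim_U H^i_c(Y_U,\mathbb Q)$.

**Facts 2.1.**

(A) By [Har], the generalised $\Pi$-eigenspace $H^i_\Pi\subset H^i_c(Y,\mathbb Q)$ maps isomorphically onto the one in ordinary cohomology. For $i=1,2$ it is a $\mathbb Q$-model of $\Pi_f$, represented by cuspidal harmonic forms. Poincaré duality pairs $H^1_\Pi$ and $H^2_\Pi$ perfectly.

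(B) Every other eigensystem in $H^1_c(Y_U,\mathbb C)$ differs from that of $\Pi$ at infinitely many primes of degree one. For cuspidal eigensystems this follows from [Ram]. For the others it follows from the absolute irreducibility of $V_pA$ over $K$.

(C) Let $B$ be $M_2(\mathbb Q)$, or the quaternion algebra ramified at exactly two inert primes $\ell$ of good reduction with $a_\ell\ne0$. Embed $PB^\times=B^\times/\mathbb Q^\times$ in $G(K)$. Then the period
$$\phi\longmapsto\int_{PB^\times(\mathbb Q)\backslash PB^\times(\mathbb A)}\phi(h)\,\chi(\operatorname{Nrd}h)\,dh$$
is non-zero on $\Pi$.

To see (C), extend $\chi$ to a Hecke character $\mu$ of $K$, so that this is the untwisted period of $\Pi\otimes\mu$. The $\mathrm{GL}_2$-period of a cuspidal representation is non-zero if its partial Asai $L$-function has a pole at $s=1$ [Fli, FZ]. Here that function is $\zeta(s)L(s,\mathrm{Ad}\,\pi\otimes\chi)$, which has such a pole. By [FH, Thm. 0.2] (see also [Lu, Thm. 1.2]), the period for $B$ is then also non-zero, unless the component at some $\ell$ ramified in $B$ is induced from two characters trivial on $\mathbb Q_\ell^\times$. For $\Pi_\ell\otimes\mu_\ell$ this exception means $a_\ell=0$.

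**Lemma 2.2.** *There is $\tau\in\mathbf F$ such that $\mathbb T\alpha=\iota(\alpha)\otimes\tau$ for all $\alpha\in H^1_\Pi$.*

*Proof.* The operators $\mathbb T_{\mathfrak q}$ also act, compatibly, on cohomology with compact support. A given element of $G_f$, or change of level, commutes with all but finitely many of them. So $\mathbb T$ induces a $G_f$-equivariant map $H^1_\Pi\to H^2_\Pi\otimes\mathbf F$. Choose a basis of $\mathbf F$ and apply Schur's lemma. ∎

Let $W$ be a smooth projective surface over a field $k$. Classes in $\mathrm{CH}^2(W,1)$ are represented by sums $\sum(C_i,u_i)$. Here each $C_i$ is a smooth projective curve mapping to $W$, each $u_i$ is a non-zero rational function on $C_i$, and the images of the divisors of the $u_i$ add up to zero. There is a pairing
$$\mathrm{CH}^2(W,1)\times\operatorname{Pic}(W)\to k^\times,\qquad \Big\langle\sum(C_i,u_i),\mathcal O(\Gamma)\Big\rangle=\prod_i u_i(\Gamma|_{C_i}),$$
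where $\Gamma$ meets each $C_i$ properly, away from the zeros and poles of $u_i$. It satisfies the projection formula and is compatible with good reduction.

Let $\mathcal P=\mathcal O(\text{diagonal}-A\times0-0\times A)$. Let $F_{\mathfrak q}$ denote the Frobenius endomorphism of a variety over $k_{\mathfrak q}$. Let $\omega_1,\omega_2$ be the two pullbacks to $A\times A$ of an invariant differential. For $c=\sum(C_i,u_i)$ on $A_K\times A_K$, put
$$\mathrm{red}(c)=\big(\langle c \bmod\mathfrak q,\ (F_{\mathfrak q}\times1)^*\mathcal P\rangle\big)_{\mathfrak q}\in\mathbf F,\qquad r(c)=\sum_i\int_{C_i(\mathbb C)}\log|u_i|\;\omega_1\wedge\overline\omega_2 .$$

**Lemma 2.3.** *If $c\in \mathrm{CH}^2(A_K\times A_K,1)_{\mathbb Q}$ is integral, then projecting it to $\mathbb L$ changes neither $\mathrm{red}(c)$ nor $r(c)$.*

*Proof.* Both invariants change sign under $[-1]\times1$ and under $1\times[-1]$. So they depend only on the component of $c$ in $h^1\otimes h^1(2)=\mathrm{Ad}(1)\oplus\mathbb Q(1)$. Correspondences preserve integrality [Sch], so the $\mathbb Q(1)$-component lies in $\mathcal O_K^\times\otimes\mathbb Q=0$. ∎

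To prove Theorem A, it therefore suffices to find an integral class $c$ with $\mathrm{red}(c)=\tau$ and $r(c)\ne0$.

## 3. Orbital integrals

### 3.1. Two spaces of test functions

Write $x^*$ for the adjugate of a $2\times2$ matrix $x$. Let
$$V=\{x\in M_2(K):\bar x=x^*\}=\Big\{\tfrac t2+\sqrt D\begin{pmatrix}y_1&y_2\\ y_3&-y_1\end{pmatrix}: t,y_i\in\mathbb Q\Big\}.$$
We write $t=\operatorname{tr}x$, $n=\det x$ and $\Delta=t^2-4n=4D(y_1^2+y_2y_3)$. The determinant has signature $(3,1)$ on $V$. The group $\mathrm{GL}_2(K)$ acts by $g\cdot x=gx\bar g^*$, and for $h\in\mathrm{GL}_2(\mathbb Q)$ we have
$$h\cdot x=\det(h)\,hxh^{-1}.\tag{3.1}$$

This representation is isomorphic to the space of binary Hermitian forms. So the orbit of a line $\mathbb Q x$ with $\det x\neq0$ is determined by $\det x$ modulo norms, both locally and globally. The stabiliser of the line in $G$ is $PB_x^\times$, where $B_x=\{h:hx=x\bar h\}$ is the quaternion algebra $(K,\det x)$. It acts by $h\cdot x=\operatorname{Nrd}(h)x$.

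Let $\mathcal S_v$ be the space of locally constant $\mathbb Q$-valued functions $\varphi$ on $\{x\in V_v:\det x\ne0\}$ which have compact support modulo $\mathbb Q_v^\times$ and satisfy $\varphi(zx)=\chi_v(z)\varphi(x)$. It is a representation of $G(K_v)$. We write $\mathcal S_v=\mathcal S_v^+\oplus\mathcal S_v^-$, according to whether $\det x$ is or is not a norm.

For a function $F$ on $V_v$ or $M_2(\mathbb Q_v)$, let $F_*(t,n)$ be the density of the push-forward of $F\,dx$ under $(\operatorname{tr},\det)$. We use $dx=dt\,dy_1dy_2dy_3$ on $V_v$ and the standard measure on $M_2(\mathbb Q_v)$. For $n\Delta\ne0$, define
$$O(\varphi;t,n)=\zeta_v(2)\,\varphi_*(t,n).$$

The second space consists of pairs $(f,\Psi)$. Here $f\in C_c^\infty(H(\mathbb Q_v),\mathbb Q)$, and $\Psi$ is a $\mathbb Q$-valued, $\mathbb Z_v^\times$-invariant Schwartz function on row vectors $\xi\in\mathbb Q_v^2$. Put $\gamma_{t,n}=\left(\begin{smallmatrix}t&-n\\1&0\end{smallmatrix}\right)$ and $\xi_0=(0,1)$. Giving $\mathrm{GL}_2(\mathbb Z_v)$ volume one, define
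$$J(f,\Psi;t,n,s)=L_v(s,\chi)^{-1}\int_{\mathrm{GL}_2(\mathbb Q_v)}f(g^{-1}\gamma_{t,n}g)\,\Psi(\xi_0g)\,\chi(\det g)\,|\det g|^s\,dg .$$
The integral is a finite combination of Tate integrals, and converges absolutely for $\operatorname{Re}s>0$.

Let $\delta(\gamma,\xi)$ be the determinant of the matrix with rows $\xi\gamma$ and $\xi$, so that $\delta(\gamma,\xi_0)=\gamma_{21}$. The map $(g,t,n)\mapsto(g^{-1}\gamma_{t,n}g,\ \xi_0g)$ is an isomorphism over $\mathbb Z$ onto the locus where $\delta$ is invertible, and $\delta$ pulls back to $\det g$. Changing variables gives
$$J(f,\Psi;t,n,1)=\frac{\zeta_v(1)\zeta_v(2)}{L_v(1,\chi)}\,(f\Psi^\chi)_*(t,n),\qquad \Psi^\chi(\gamma)=\int\Psi(\xi)\chi(\delta(\gamma,\xi))\,d\xi.\tag{3.2}$$

We say that $\varphi$ *matches* $(f,\Psi)$ if $O(\varphi;t,n)=J(f,\Psi;t,n,1)$ whenever $n\Delta\ne0$.

### 3.2. Matching at good primes

Let $v\nmid 2D$, and let $\Psi^0$ be the characteristic function of $\mathbb Z_v^2$. Consider the subsets of $\mathbb Z_v^2$
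$$\Omega_0=\{(t,n):n\in\mathbb Z_v^\times\},\qquad \Omega_d=\{(t,n):t\in\mathbb Z_v^\times,\ \operatorname{ord}_vn=d\}\quad(d\ge1).$$
Let $\varphi^d\in\mathcal S_v$ equal $1$ on the elements of $V_v\cap M_2(\mathcal O_v)$ with $(t,n)\in\Omega_d$, and vanish outside their scalar multiples. Define $f^d$ in the same way using $M_2(\mathbb Z_v)$.

**Lemma 3.1.** *(i) For every $d\ge0$, $\varphi^d$ matches $(f^d,\Psi^0)$.*

*(ii) If $v$ splits in $K$, identify $V_v$ with $M_2(\mathbb Q_v)$ using a prime above $v$. Then every $f$, viewed in $\mathcal S_v$, matches $(f,\Psi^0)$.*

*Proof.* Part (ii) is immediate from (3.2).

For (i) we use a calculation familiar from [Zag]. For non-zero $b\in\mathbb Z_v$, let $N_i(b)$ be the number of square roots of $b$ modulo $v^i$, and put
$$N(b,X)=(1+X)^{-1}\sum_{i\ge0}N_i(b)X^i.$$
Write $b=v^{2k}b_0$ with $v^2\nmid b_0$. If $v^2\mid b$, then $N_0(b)=N_1(b)=1$ and $N_i(b)=vN_{i-2}(b/v^2)$ for $i\geq2$. Induction on $k$ gives
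$$N(b,X)=\sum_{j<k}(vX^2)^j+\frac{(vX^2)^k}{1-\left(\frac{b_0}{v}\right)X}.\tag{3.3}$$

By homogeneity we may take $(t,n)\in\Omega_d$. Solving for $y_2$, we find that $\varphi^d_*(t,n)$ is the integral of $|y_3|^{-1}$ over the $(y_1,y_3)\in\mathbb Z_v^2$ with $y_1^2\equiv\Delta/4D \pmod{y_3}$. Hence $O=N(\Delta/D,1/v)$.

In (3.2), conjugation by $\mathrm{GL}_2(\mathbb Z_v)$ lets us replace $\Psi^\chi(\gamma)$ by $\chi(\gamma_{21})$. The same computation then gives $J=N(\Delta,\chi(v)/v)$. The two values agree by (3.3), because $\chi(v)=\left(\frac Dv\right)$. ∎

### 3.3. Matching at bad and auxiliary primes

Let $v$ be any prime. Call $\varphi\in\mathcal S_v^+$ *non-scalar* if $\varphi(1)=0$. Call $(f,\Psi)$ *cyclic* if, on the support of $f$, we have $\gamma_{21}\ne0$, the determinant is a norm, and $\Psi^\chi(\gamma)$ is a non-zero constant times $\chi(\gamma_{21})$. Given the first two conditions, the third holds whenever $\Psi$ is the characteristic function of a small enough invariant neighbourhood of $\mathbb Z_v^\times\xi_0$.

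**Lemma 3.2.** *Every non-scalar $\varphi$ matches a cyclic pair, and every cyclic pair matches a non-scalar $\varphi$.*

*Proof.* The map $(\operatorname{tr},\det)$ is a submersion onto $\mathbb Q_v^2$, both from the non-scalar elements of $V_v$ and from the matrices with $\gamma_{21}\ne0$. So in each case push-forward is a surjection between spaces of $\mathbb Q$-valued test functions.

Now average over scalars against $\chi_v$. We see that the functions $\varphi_*$ and $(f\Psi^\chi)_*$ range over the same space. It consists of the locally constant functions $F(t,n)$, supported where $n$ is a norm and compactly supported modulo scaling, with $F(zt,z^2n)=\chi_v(z)|z|F(t,n)$. ∎

Next let $\ell$ be an odd inert prime and $w=\left(\begin{smallmatrix}0&1\\ \ell&0\end{smallmatrix}\right)$. Let $I\subset\mathrm{GL}_2(\mathbb Z_\ell)$ and $I_K\subset\mathrm{GL}_2(\mathcal O_\ell)$ be the upper triangular Iwahori subgroups. Let $\varphi^w\in\mathcal S_\ell^-$ equal $1$ on $V_\ell\cap wI_K$ and vanish outside its scalar multiples. Put
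$$f^w=\mathbf 1_{\mathbb Q_\ell^\times wI},\qquad \Psi^w=\mathbf 1_{\mathbb Z_\ell^2}-\ell\,\mathbf 1_{\mathbb Z_\ell^2w}.$$
Note that $\int\Psi^w=0$.

**Lemma 3.3.** *The function $\varphi^w$ matches a non-zero multiple of $(f^w,\Psi^w)$.*

*Proof.* All elements of $V_\ell\cap wI_K$ and of $wI$ have Eisenstein characteristic polynomials. In both sets, fix every coordinate except the lower left one. Then $n$ is an affine function of that coordinate with unit slope. So both characteristic functions push forward to a positive constant on the set of Eisenstein polynomials.

For $\gamma\in wI$ we have $\operatorname{ord}\delta(\gamma,\xi)=\min(2\operatorname{ord}\xi_1,\,1+2\operatorname{ord}\xi_2)$. Hence $(\Psi^w)^\chi(\gamma)=2(\ell-1)/(\ell+1)$. Now apply (3.2). ∎

### 3.4. Global test data

Fix two odd inert primes $\ell_1,\ell_2$ of good reduction for $A$. They will be specified in §6.

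**Definition 3.4.** A *test datum* is a triple $\mathfrak d=(\varphi,f,\Psi)$ of pure tensors as follows. There is a finite set $S$ of primes, disjoint from $\{\ell_1,\ell_2\}$ and containing the primes dividing $2D$ and the bad primes of $A$, such that:

- at $v\in S$, the function $\varphi_v$ is non-scalar and matches the cyclic pair $(f_v,\Psi_v)$;
- at $\ell_1$ and $\ell_2$, the triple is $(\varphi^w,f^w,\Psi^w)$;
- elsewhere, it is $(\varphi^0,f^0,\Psi^0)$.

**Set-up 3.5.** Given $\mathfrak d$, fix a sufficiently divisible integer $M$ whose set of prime factors is $S\cup\{\ell_1,\ell_2\}$. Let $X/\mathbb Q$ be the compactified modular curve of full level $M$. Fix a neat $U\subset G_f$ which is maximal away from $M$ and fixes $\varphi$, such that $\chi\circ\det$ is trivial on $U_H=U\cap H(\mathbb A_f)$.

Choose an integral polynomial $e$ in the Hecke operators $T_v$, for finitely many split $v\nmid M$, with $e(\pi)\ne0$ and the following properties.

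- It kills the cuspidal divisors on $X$ that are invariant under the centre.
- It kills all cuspidal representations of $H(\mathbb A)$ contributing to $H^1(X)$, except $\pi$ and $\pi\otimes\chi$.
- For a suitable choice of prime above each $v$, it acts on $H^1_c(Y_U,\mathbb Q)$ as $e(\pi)$ times the projector onto the $\Pi$-part.

Such an $e$ exists by Fact 2.1(B), and because $\pi$ and $\pi\otimes\chi$ are the only representations with base change $\Pi$.

Write $e^2\varphi$ and $e^2f$ for the result of applying $e^2$ to $\varphi$ and $f$. For $\mathfrak q$ prime to all of these data, let $\varphi^{[\mathfrak q]}$ and $f^{[\mathfrak q]}$ be obtained from them by replacing the factor at $q$ by $\varphi^{\deg\mathfrak q}$ and $f^{\deg\mathfrak q}$.

Let $\mathcal Q_{\mathfrak q}$ be the set of imaginary quadratic numbers $\lambda$, modulo $\mathbb Q_{>0}$, such that $\ell_1$ ramifies in $\mathbb Q(\lambda)$ and $|\lambda|_{\mathfrak Q}<|\bar\lambda|_{\mathfrak Q}$. If $\lambda\in\mathcal Q_{\mathfrak q}$ has trace $t$ and norm $n$, then $K(\lambda)$ is a biquadratic CM field. Its real quadratic subfield is $L=\mathbb Q(\sqrt{D\Delta})$, with character $\chi_L$. Define
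$$I_{\mathfrak q}(\lambda)=\operatorname{Im}(\lambda)\,L(1,\chi_L)\prod_v\frac{O(\varphi^{[\mathfrak q]}_v;t,n)}{L_v(1,\chi_L)},$$
extended linearly at the primes occurring in $e$. Almost all factors equal $1$ by (3.3). By Lemmas 3.1–3.3, replacing $O$ by $J(f^{[\mathfrak q]}_v,\Psi_v;t,n,1)$ multiplies $I_{\mathfrak q}(\lambda)$ by a non-zero constant independent of $\mathfrak q$ and $\lambda$.

## 4. The automorphic intersection formula

Realise hyperbolic 3-space $\mathfrak h^3$ as one sheet of $\{z\in V\otimes\mathbb R:\det z=-1\}$. For $\det x>0$, let $\mathfrak h_x$ be the plane orthogonal to $x$, co-oriented by $x$. Let
$$\mathcal S^B=\mathcal S^-_{\ell_1}\otimes\mathcal S^-_{\ell_2}\otimes{\bigotimes_{v\ne\ell_1,\ell_2}}'\mathcal S_v^+ .$$
For $\varphi\in\mathcal S^B$ fixed by $U$, put
$$C(\varphi)=\sum_{g\in G_f/U}\ \sum_{\substack{x\in V/\mathbb Q^\times\\ \det x>0}}\varphi(g^{-1}\cdot x)\,[\mathfrak h_x\times\{g\}].$$
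Replacing $x$ by $-x$ reverses both the sign and the co-orientation, so this is well defined. It descends to a finite combination of immersed surfaces in $Y_U$. These are compact, because each $B_x$ that occurs is ramified at $\ell_1$ and $\ell_2$. We obtain a $G_f$-equivariant map $C\colon\mathcal S^B\to H^1_c(Y,\mathbb Q)$, and we write $C(\varphi)_\Pi$ for the $\Pi$-component.

We also use the properly immersed surface
$$C_1=H(\mathbb Q)\backslash(\mathfrak h_1\times H(\mathbb A_f)/U_H),$$
oriented by $\chi(\det h)$ times a fixed orientation of $\mathfrak h_1$. For $\beta\in H^2_c(Y,\mathbb Q)$, put $\operatorname{per}(\beta)=\operatorname{vol}(U_H)\langle\beta,C_1\rangle$, using a $\mathbb Q$-valued Haar measure and any small enough $U$. Then $\operatorname{per}(h\beta)=\chi(\det h)\operatorname{per}(\beta)$ for $h\in H(\mathbb A_f)$. For a test datum $\mathfrak d$, define
$$P(\mathfrak d)=\operatorname{per}\big(\iota\,C(\varphi)_\Pi\big)\in\mathbb Q .$$

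**Theorem 4.1.** *Let $\mathfrak d$ be a test datum. There is a real number $\kappa\ne0$, and for almost all $\mathfrak q$ there are units $\epsilon_\lambda$ of $K(\lambda)$ for $\lambda\in\mathcal Q_{\mathfrak q}$, almost all equal to $1$, such that:*

*(i) $\log|\epsilon_\lambda|=\kappa\,I_{\mathfrak q}(\lambda)$;*

*(ii) the family $\big(\prod_\lambda\epsilon_\lambda\bmod\mathfrak Q\big)_{\mathfrak q}$ lies in $\mathbb Q^\times\cdot P(\mathfrak d)\,\tau\subset\mathbf F$.*

*Proof.* After scaling, we may assume that $\varphi$ is integer-valued. We have $C(e^2\varphi)=e(\pi)^2C(\varphi)_\Pi$ in rational cohomology. By Lemma 2.2, the family $\langle\mathbb T_{\mathfrak q}C(e^2\varphi),C_1\rangle$ therefore lies in $\mathbb Q^\times\cdot P(\mathfrak d)\tau$. We compute this family.

*Step 1: closed geodesics.* The fibre of $\varpi_2$ over $[z,g]$ is the set of sublattices $\Lambda'\subset\Lambda=g_q\mathcal O_q^2$ with $\Lambda/\Lambda'\cong k_{\mathfrak q}$. The map $\varpi_1$ replaces $\Lambda$ by $\Lambda'$. On an element preserving both lattices, $\mathfrak S_{\mathfrak q}$ is the ratio of the eigenvalues on $\Lambda/\Lambda'$ and $\Lambda'/\mathfrak q\Lambda$. Up to an inversion depending only on conventions, the projection formula gives
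$$\langle\mathbb T_{\mathfrak q}C(e^2\varphi),C_1\rangle=\mathfrak S_{\mathfrak q}(Z),$$
where $Z$ is the 1-cycle cut out by $\varpi_1^*C(e^2\varphi)$ on $\varpi_2^*C_1$.

For every $x$ that occurs, the factor $\varphi^w$ forces $\Delta\ne0$ and forces $\ell_1$ to ramify in $\mathbb Q(\sqrt\Delta)$. The plane $\mathfrak h_x$ meets $\mathfrak h_1$ exactly when $\Delta<0$. It then does so transversally, along the geodesic joining the two eigenlines of $x$. Orient this geodesic towards the eigenline whose eigenvalue has positive imaginary part. The set of $x\in V\otimes\mathbb R$ with $\Delta<0$ is connected, so this is the intersection orientation, up to a sign independent of $x$.

Let $H_x$ be the centraliser of $x$ in $H$. Then $H_x(\mathbb Q)=L^\times/\mathbb Q^\times$, with $L$ real quadratic. So $H_x(\mathbb Q)\cap hU_Hh^{-1}$ is infinite cyclic for each $h\in H(\mathbb A_f)$. Let $\nu_h$ be the generator that translates in the positive direction.

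As $x$ and $-x$ contribute equally, $2Z$ is a sum of closed geodesics indexed by the $H(\mathbb Q)$-orbits of triples $(x,h,\Lambda')$. Here $x\in V/\mathbb Q_{>0}$ has $\Delta<0$, $h\in H(\mathbb A_f)/U_H$, and $H(\mathbb Q)$ acts on $x$ by conjugation. Write $x'=h_q^{-1}xh_q$ and $h_q^{-1}\Lambda'=g\mathcal O_q^2$. The multiplicity of the geodesic is
$$(e^2\varphi)^q(h^{-1}xh)\cdot\varphi^0_q(g^{-1}\cdot x'),$$
where the superscript $q$ omits the factor at $q$. The sign $\chi(\det h)$ in the orientation of $C_1$ has cancelled the one coming from (3.1).

*Step 2: the factor at $q$.* Fix $(x,h)$, and identify $\Lambda$ with $\mathcal O_q^2$. Suppose the multiplicity is non-zero for some $\Lambda'$. After scaling $x'$ we have $x'\in g\,\mathrm{GL}_2(\mathcal O_q)\,\bar g^*$, so $x'$ is integral and $\operatorname{ord}_qn=\deg\mathfrak q$.

Suppose first that $x'\not\equiv0\pmod{\mathfrak q}$, which is automatic if $q$ splits. Then $\Lambda'=x'\Lambda+\mathfrak q\Lambda$ is the only possible lattice. Conversely, this lattice gives $\varphi^0_q(g^{-1}\cdot x')=1$ for every such $x'$. This is clear for split $q$, and for inert $q$ it follows by diagonalising the Hermitian form $x'$ over $\mathcal O_q$. There are two subcases.

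- If $t$ is not a unit, then $x'$ is non-zero and nilpotent modulo $\mathfrak q$. Since $\nu_h$ commutes with it, $\mathfrak S_{\mathfrak q}(\nu_h)=1$.
- If $t$ is a unit, then exactly one eigenvalue $\lambda$ of $x$ lies in $\mathcal Q_{\mathfrak q}$, and $\Lambda'/\mathfrak q\Lambda$ is the reduction of the other eigenline. Let $\mathrm{ev}_\lambda(\nu)\in L^\times$ be the eigenvalue of $\nu$ on the $\lambda$-eigenline divided by its other eigenvalue. Then $\mathfrak S_{\mathfrak q}(\nu_h)=\mathrm{ev}_\lambda(\nu_h)\bmod\mathfrak Q$.

In the remaining case, $q$ is inert and $x'=qx_0$ with $x_0\in\mathrm{GL}_2(\mathcal O_q)$. The possible lattices all have the same multiplicity. They correspond to the lines in $k_{\mathfrak q}^2$ stable under $\sigma\colon \xi\mapsto x_0\bar \xi$, and $\sigma$ commutes with $\nu_h$. A line can contribute non-trivially only if $\nu_h$ has distinct eigenvalues modulo $\mathfrak q$ and the line is one of its eigenlines. Either both eigenlines are $\sigma$-stable or neither is, and their contributions are inverse. So this case contributes nothing.

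Thus only the support of $\varphi^{\deg\mathfrak q}$ matters. This proves (ii), with
$$\epsilon_\lambda=\prod_{h\in H_x(\mathbb Q)\backslash H(\mathbb A_f)/U_H}\mathrm{ev}_\lambda(\nu_h)^{\varphi^{[\mathfrak q]}(h^{-1}xh)}.$$
Here $x$ represents the unique $H(\mathbb Q)$-conjugacy class in $V$ with eigenvalue $\lambda$.

*Step 3: absolute values.* The number $\log|\mathrm{ev}_\lambda(\nu_h)|$ is $\operatorname{sgn}(\operatorname{Im}\lambda)$ times the translation length of $\nu_h$.

Fix an invariant volume form on $H$ over $\mathbb Q$. Dividing it by the form $dx/(dt\,dn)$ on the conjugacy class of $x$ gives an invariant form $\omega_x$ on $H_x$. By homogeneity, length measure on $H_x(\mathbb R)$ is a fixed constant times $|\Delta|^{1/2}|\omega_x|_\infty$.

The torus $H_x$ has Tamagawa number $2$. So $H_x(\mathbb Q)\backslash H_x(\mathbb A)$ has volume $2L(1,\chi_L)$ for the measure $|\omega_x|_\infty\prod_vL_v(1,\chi_L)|\omega_x|_v$. Unfolding gives
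$$\sum_h\varphi^{[\mathfrak q]}(h^{-1}xh)\operatorname{length}(\nu_h)=\kappa_0\,|\Delta|^{1/2}L(1,\chi_L)\prod_v\frac{(\varphi^{[\mathfrak q]}_v)_*(t,n)}{L_v(1,\chi_L)},$$
where $\kappa_0\ne0$ is independent of $\mathfrak q$ and $\lambda$. Since $|\Delta|^{1/2}=2|\operatorname{Im}\lambda|$, this proves (i). ∎

## 5. The motivic intersection formula

### 5.1. Main result

The non-cuspidal complex points of $X$ are
$$\mathrm{GL}_2(\mathbb Q)\backslash\big((\mathbb C\smallsetminus\mathbb R)\times\mathrm{GL}_2(\mathbb A_f)\big)/U(M),$$
where $U(M)$ is the principal congruence subgroup. The point $[z,g]$ is the curve $E=\mathbb C/(\mathbb Zz+\mathbb Z)$ up to isogeny. We identify $H_1(E,\mathbb Q)$ with $\mathbb Q^2$ by $\xi\mapsto\xi_1z+\xi_2$, and the level structure is $\eta(\xi)=\xi g^{-1}$.

An element $\gamma$ fixing $z$ defines $\theta\in\operatorname{End}(E)\otimes\mathbb Q$, whose matrix with respect to $\eta$ is $\theta_\eta=g^{-1}\gamma g$. If $\lambda$ has trace $t$ and norm $n$, then $\gamma_{t,n}$ fixes $z=\lambda$ and acts on $\operatorname{Lie}E$ by $\lambda$.

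Put $\varepsilon(z,g)=\operatorname{sgn}(\operatorname{Im}z)\chi(\det g)$, and define
$$\mathcal E(z,g;s)=\varepsilon(z,g)\,\pi^{-s}\Gamma(s)\,|\det g|^s\sum_{\xi\in\mathbb Q^2\smallsetminus0}\Psi(\xi g)\frac{|\operatorname{Im}z|^s}{|\xi_1z+\xi_2|^{2s}} .$$
This is holomorphic at $s=1$, since $\int\Psi=0$. Set
$$R(\mathfrak d)=\sum_\phi\int_{X(\mathbb C)}\mathcal E(\,\cdot\,;1)\;(f\phi)\wedge\overline\phi ,$$
where $\phi$ runs over an orthonormal basis of the holomorphic differentials belonging to $\pi$ and $\pi\otimes\chi$, and $f$ acts by right translation.

**Theorem 5.1.** *Let $\mathfrak d$ be a test datum. There are an integral class $c\in\mathrm{CH}^2(A_K\times A_K,1)_{\mathbb Q}$ and a real number $\kappa'\ne0$, and for almost all $\mathfrak q$ there are units $u_\lambda$ of $K(\lambda)$ for $\lambda\in\mathcal Q_{\mathfrak q}$, almost all equal to $1$, such that:*

*(i) $\log|u_\lambda|=\kappa'I_{\mathfrak q}(\lambda)$;*

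*(ii) $\mathrm{red}(c)=\big(\prod_\lambda u_\lambda\bmod\mathfrak Q\big)_{\mathfrak q}$;*

*(iii) $r(c)\in\mathbb C^\times\cdot R(\mathfrak d)$.*

The proof occupies the rest of this section. After scaling, we may assume that $f$ is integer-valued.

### 5.2. Construction of the class

Let $\Phi$ be the symplectic Fourier transform of $\Psi$. It is $\mathbb Q$-valued, because $\Psi$ is $\mathbb Q$-valued and $\widehat{\mathbb Z}^\times$-invariant. The functional equation and Kronecker's second limit formula give
$$\mathcal E(\,\cdot\,;1)=-2\varepsilon\log|g_\Phi|,$$
where $g_\Phi$ is the product of Siegel units with exponents given by $\Phi$ [Kat, §§1, 3].

The local factors of $\Phi$ at $\ell_1$ and $\ell_2$ vanish at $0$. So only torsion points of order divisible by $\ell_1\ell_2$ occur in $g_\Phi$. Siegel units whose level is not a prime power are integral over $\mathbb Z[j]$, and so are their inverses [KL, Ch. 2, Thm. 2.2]. The locally constant function $\varepsilon$ is defined over $K$, by the Weil pairing.

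Hence a power $u$ of $g_\Phi^{\,\varepsilon}$ is a modular unit on $X_K$ such that $u^{\pm1}$ are integral over $\mathbb Z[j]$, and $\log|u|$ is a non-zero multiple of $\mathcal E(\,\cdot\,;1)$.

Let $[f]$ be the correspondence on $X$ given by
$$[z,g]\longmapsto\sum_{h\in\mathbb Q_{>0}\backslash\mathrm{GL}_2(\mathbb A_f)/U(M)}f(h)\,[z,gh].$$
Let $[e]$ be $e$ composed with the sum of the central diamond operators. Then $[e]$ is symmetric, commutes with $[f]$, and kills all cuspidal divisors. Also $[e]^2[f]=m_0[e^2f]$, where $m_0=|(\mathbb Z/M)^\times|$.

Put the function $u\circ\mathrm{pr}_1$ on each component of $[e]$, with its multiplicity. The total divisor is $\sum_P\operatorname{ord}_P(u)\,\{P\}\times[e]P=0$. So we obtain a class $c'\in\mathrm{CH}^2(X_K\times X_K,1)$.

Let $\Gamma=[e][f]$. The bundle $\mathcal O(\Gamma)$ is trivial on $\{P\}\times X$ and $X\times\{P\}$ for every cusp $P$. The image of $\Gamma$ on $\operatorname{Pic}^0(X)$ involves only $\pi$ and $\pi\otimes\chi$, so over $K$ it is isogenous to a power of $A$. By the Manin–Drinfeld theorem and the seesaw principle, there are $m_1\ge1$ and maps $\psi_i,\psi_i'\colon X_K\to A_K$ sending all cusps to $0$ such that
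$$\mathcal O(m_1\Gamma)\cong\bigotimes_i(\psi_i\times\psi'_i)^*\mathcal P.\tag{5.1}$$
We define
$$c=\frac1{m_0m_1}\sum_i(\psi_i\times\psi'_i)_*c'.$$

*Proof of (iii).* Compare the harmonic representatives of the Chern classes in (5.1). This shows that $\sum_i(\psi_i\times\psi_i')^*(\omega_1\wedge\overline\omega_2)$ is a non-zero constant times $\sum_\phi\mathrm{pr}_1^*(f\phi)\wedge\mathrm{pr}_2^*\overline\phi$. Integrating this against $\log|u|$ over $[e]$ gives a non-zero constant times $R(\mathfrak d)$. ∎

*Proof of integrality.* By [Sch], it suffices to extend $c$ to a regular proper model over a finite extension of each non-archimedean completion of $K$. The class $c$ is a combination of cycles $(X',u')$. Here $X'$ is a modular curve of full level, the map $X'\to A\times A$ sends all cusps to $0$, and $u'^{\pm1}$ are integral over $\mathbb Z[j]$.

Choose a finite extension over which $A$ is semistable and all the cusps are rational. Blowing up the singular points of the square of the minimal regular model of $A$ gives a regular proper model $\mathcal W$. It contains the square of the Néron model.

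Let $\mathcal X'$ be the normalisation of the $j$-line in $X'$. It is smooth along the cusps [KaM, Ch. 10]. By the Néron property, the rational map $\mathcal X'\dashrightarrow\mathcal W$ is a morphism near the cusps, and sends them to the zero section. Away from the cusps, $u'$ is a unit on $\mathcal X'$.

So on the normalised graph of this rational map, the divisor of $u'$ is a degree zero combination of cusp sections. Its push-forward to $\mathcal W$ vanishes, and the cycle extends. ∎

### 5.3. Fixed points of Frobenius

For $\lambda\in\mathcal Q_{\mathfrak q}$, put
$$u_\lambda=\prod_{(E,\eta,\theta)}u(E,\eta)^{f^{[\mathfrak q]}(\theta_\eta)},$$
where $(E,\eta)$ runs over the non-cuspidal points of $X(\mathbb C)$ and $\theta$ acts on $\operatorname{Lie}E$ by $\lambda$. This is a finite product of algebraic units, since CM curves have integral $j$-invariant. The weighted set of triples is stable under $\operatorname{Aut}(\mathbb C/K(\lambda))$. So $u_\lambda$ is a unit of $K(\lambda)$.

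*Proof of (ii).* Discard the finitely many $\mathfrak q$ at which any of our data has bad reduction. The maps $\psi_i$ commute with $F_{\mathfrak q}$. So (5.1) and the projection formula give
$$m_0\,\mathrm{red}(c)=\big(\langle c',(F_{\mathfrak q}\times1)^*\Gamma\rangle\big)_{\mathfrak q}.$$

We first check that no cusps intervene. At a cusp, the multiplicative part of the Tate module defines one of the two $I$-orbits on $\mathbb P^1(\mathbb Q_{\ell_1})$. Frobenius and the components of $[e]$ preserve this orbit. The components of $[f]$ change it, since $f_{\ell_1}=f^w$. So no component of $(F_{\mathfrak q}\times1)^*\Gamma$ meets a component of $[e]$ at a pair of cusps.

Away from the cusps, the Hecke correspondences are étale and $dF_{\mathfrak q}=0$, so all intersections are transversal. Therefore $\mathrm{red}(c)$ is given by the product of $u$ over the fixed points of $[e^2f]\circ F_{\mathfrak q}$.

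These fixed points are the triples $(E_0,\eta,\theta)$ over $\overline k_{\mathfrak q}$ in which $\theta$ is the Frobenius isogeny followed by a quasi-isogeny prime to $q$. We take $\theta$ modulo positive scalars, and the multiplicity is $(e^2f)^q(\theta_\eta)$. The factor at $\ell_1$ forces $\mathbb Q(\theta)$ to be an imaginary quadratic field ramified at $\ell_1$.

Suppose $E_0$ is ordinary. Then the condition on $\theta$ says that it is $q$-integral, that $(t,n)\in\Omega_{\deg\mathfrak q}$, and that it kills $\operatorname{Lie}E_0$. The order $\mathbb Z_q[\theta]$ is maximal. By the Serre–Tate theory of canonical lifts, reduction modulo $\mathfrak Q$ is a bijection from the triples occurring in the $u_\lambda$, for $\lambda\in\mathcal Q_{\mathfrak q}$, to these fixed points. So they contribute $\prod_\lambda u_\lambda\bmod\mathfrak Q$.

Suppose $E_0$ is supersingular. Then the condition on $\theta$ is just $\operatorname{ord}_qn=\deg\mathfrak q$. The algebra $\mathbb Q_q(\theta)$ is a field, and its ring of integers acts on the formal group of $E_0$. For each embedding of this ring in $\overline{\mathbb Z}_q$ that lifts its action on $\operatorname{Lie}E_0$, there is a unique lift of $E_0$ together with this action [Gro].

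Fix $(t,n)$, and consider all triples in characteristic zero with this trace and norm and with endomorphism ring maximal at $q$. By the previous paragraph they map onto the corresponding supersingular triples, either one-to-one or two-to-one. The weighted product of $u$ over them is a unit fixed by $\operatorname{Aut}(\mathbb C/K)$, hence a root of unity in $K$. So the supersingular contribution is killed by $24$, and it vanishes in $\mathbf F$. ∎

*Proof of (i).* Put $\gamma=\gamma_{t,n}$. Up to a fixed non-zero constant, $\log|u_\lambda|$ is the value at $s=1$ of the finite sum
$$\sum_{g\in\mathbb Q[\gamma]^\times\backslash\mathrm{GL}_2(\mathbb A_f)/U(M)}f^{[\mathfrak q]}(g^{-1}\gamma g)\,\mathcal E(\lambda,g;s).$$
The group $\mathbb Q[\gamma]^\times$ acts freely on $\mathrm{GL}_2(\mathbb A_f)/U(M)$, and simply transitively on $\mathbb Q^2\smallsetminus0$. So for $\operatorname{Re}s>1$ the sum unfolds to
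$$\frac{\pi^{-s}\Gamma(s)}{\operatorname{vol}U(M)}\operatorname{sgn}(\operatorname{Im}\lambda)\,|\operatorname{Im}\lambda|^s\,L(s,\chi)L(s,\chi_L)\prod_v\frac{J(f^{[\mathfrak q]}_v,\Psi_v;t,n,s)}{L_v(s,\chi_L)} .$$
Almost all factors equal $1$, because the local integral is then the unramified Tate integral of $\chi\circ N_{\mathbb Q(\lambda)/\mathbb Q}$. We may therefore set $s=1$, and (i) follows from the matching in §3.4. ∎

### 5.4. Comparison of the two formulae

**Corollary 5.2.** *For each test datum $\mathfrak d$ there is an integral class $c_{\mathfrak d}$ with $\mathrm{red}(c_{\mathfrak d})=P(\mathfrak d)\,\tau$ and $r(c_{\mathfrak d})\in\mathbb C^\times\cdot R(\mathfrak d)$.*

*Proof.* The field $K(\lambda)$ has unit rank one. A unit of absolute value $1$ in it is a root of unity of order dividing $24$.

If every $I_{\mathfrak q}(\lambda)$ vanishes, then Theorems 4.1 and 5.1 give $P(\mathfrak d)\tau=0=\mathrm{red}(c)$, and we take $c_{\mathfrak d}=c$.

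Otherwise, one non-zero value shows that $\kappa'/\kappa=a/b$ for non-zero integers $a,b$. Then $u_\lambda^{24b}=\epsilon_\lambda^{24a}$ for all $\mathfrak q$ and $\lambda$. So a non-zero rational multiple of $c$ has the required properties. ∎

## 6. Non-vanishing results

### 6.1. The automorphic period

For $\det x>0$, let $\operatorname{per}_x$ be the functional on $H^2_\Pi$ defined like $\operatorname{per}$, with $PB_x^\times$, $\mathfrak h_x$ and $\chi\circ\operatorname{Nrd}$ in place of $H$, $\mathfrak h_1$ and $\chi\circ\det$.

**Lemma 6.1.** *If $B_x$ is as in Fact 2.1(C), then $\operatorname{per}_x\ne0$.*

*Proof.* Represent $\beta\in H^2_\Pi\otimes\mathbb C$ by a cuspidal harmonic form on $\mathfrak h^3\times G_f$. Integrate $\chi(\operatorname{Nrd}h)\,h^*\beta$ over $PB_x^\times(\mathbb Q)\backslash PB_x^\times(\mathbb A)$, and restrict to $\mathfrak h^3\times\{1\}$. This gives a closed 2-form $\beta^\natural$ on $\mathfrak h^3$, invariant under the identity component of $PB_x^\times(\mathbb R)$.

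An invariant 2-form is the pullback of the area form of $\mathfrak h_x$ under orthogonal projection, times a function of the signed distance to $\mathfrak h_x$. Since $\beta^\natural$ is closed, this function is constant. Restricting to $\mathfrak h_x$ shows that the constant is $\operatorname{per}_x(\beta)$, up to a non-zero factor.

So if $\operatorname{per}_x=0$, then every $\beta^\natural$ vanishes. The automorphic period then kills all $G(\mathbb C)$-translates of the cohomological vectors of $\Pi$. These span a dense subspace of the smooth vectors, which contradicts Fact 2.1(C). ∎

By Lemma 6.1 there is $\alpha_0\in H^1_\Pi$ with $\operatorname{per}(\iota\alpha_0)\ne0$. **We now choose $\ell_1,\ell_2$** so that $a_{\ell_i}\ne0$ and $\alpha_0$ is spherical at both primes.

**Proposition 6.2.** *There is a test datum $\mathfrak d$ with $P(\mathfrak d)\ne0$.*

*Proof.* Choose $x$ with $\det x>0$ such that $B_x$ is ramified exactly at $\ell_1$ and $\ell_2$. The surface defining $\operatorname{per}_x$ is $C(\varphi)$ for a function $\varphi\in\mathcal S^B$ supported near the line through $x$. So by Lemma 6.1 and Poincaré duality, the equivariant map $\varphi\mapsto C(\varphi)_\Pi$ is non-zero on $\mathcal S^B$. We study it with complex coefficients.

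*The primes $\ell=\ell_i$.* Let $x_\ell=\sqrt D\,w$. Its quaternion algebra is $B_\ell=\left\{\left(\begin{smallmatrix}a&b\\ \ell\bar b&\bar a\end{smallmatrix}\right)\right\}$. The group $B_\ell^\times$ is generated by $w$ and a subgroup of $I_K$. The representation $\mathcal S_\ell^-$ is compactly induced from the character $\chi\circ\operatorname{Nrd}$ of the compact group $PB_\ell^\times$.

This group acts transitively on $\mathbb P^1(K_\ell)$, so the character occurs at most once in the principal series $\Pi_\ell$. It does occur, on $\phi_\ell-w\phi_\ell$, where $\phi_\ell$ is a spherical vector. Hence $\operatorname{Hom}_{G(K_\ell)}(\mathcal S_\ell^-,\Pi_\ell)$ is spanned by
$$C_\ell(\varphi)=\int_{G(K_\ell)/PB_\ell^\times}\varphi(g\cdot x_\ell)\,g(\phi_\ell-w\phi_\ell)\,dg .$$

For $x\in V_\ell\cap wI_K$, the involution $\Lambda\mapsto x\overline\Lambda$ of the Bruhat–Tits tree inverts the standard edge and no other. So $\varphi^w(g\cdot x_\ell)\ne0$ only if $g$ preserves that edge, that is, $g\in I_K\cup wI_K$ modulo scalars. On both cosets the integrand for $\varphi^w$ equals $\phi_\ell-w\phi_\ell$. Thus $C_\ell(\varphi^w)$ is a non-zero multiple of this vector.

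The global map therefore factors as $C_{\ell_1}\otimes C_{\ell_2}\otimes C'$, and $C'$ is surjective by irreducibility. Since $w\in H(\mathbb Q_\ell)$ and $\chi(\det w)=-1$, replacing $\phi_\ell$ by $\phi_\ell-w\phi_\ell$ doubles the value of $\operatorname{per}\circ\,\iota$. By the choice of $\ell_1$ and $\ell_2$, there is then a $\mathbb Q$-valued pure tensor $\varphi\in\mathcal S^B$, with factors $\varphi^w$ at $\ell_1$ and $\ell_2$, such that $\operatorname{per}(\iota C(\varphi)_\Pi)\ne0$.

*The primes in $S$.* Take $S$ large enough that $\varphi_v=\varphi^0$ at all the remaining primes. We make $\varphi_v$ non-scalar for each $v\in S$ in turn.

Fixing the other factors gives a $G(K_v)$-map $C_v$ from $\mathcal S_v^+$ to an admissible subrepresentation of $H^1_\Pi$. The functional $\operatorname{per}\circ\,\iota\circ C_v$ is non-zero. Suppose it vanished on all non-scalar functions. Then it would be a non-zero multiple of evaluation at $1$. By equivariance $C_v$ would be injective, and $\mathcal S_v^+$ would be admissible.

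This is false. Indeed, let $U_v\subset G(K_v)$ be a small compact open subgroup. An element of $H(\mathbb Q_v)$ conjugate into $U_v$ has $\operatorname{tr}^2/\det$ close to $4$, so its determinant is a square. Hence every $U_v$-orbit in the non-compact space $G(K_v)/H(\mathbb Q_v)$ supports a $U_v$-invariant element of $\mathcal S_v^+$.

So we may take $\varphi_v$ non-scalar for all $v\in S$. Lemma 3.2 completes $\varphi$ to a test datum. ∎

### 6.2. The regulator

**Proposition 6.3.** *There is a test datum $\mathfrak d$ with $R(\mathfrak d)\ne0$.*

*Proof.* For Whittaker functions $W,W'$ of the tempered representation $\pi_v$, let
$$Z(W,W',\Psi)=\int_{N(\mathbb Q_v)\backslash\mathrm{GL}_2(\mathbb Q_v)}W(g)\overline{W'(g)}\,\Psi(\xi_0g)\,\chi(\det g)\,|\det g|\,dg,$$
where $N$ is the upper unipotent subgroup. Put $\Theta_v(f,\Psi)=\sum_WZ(\pi_v(f)W,W,\Psi)$, summed over an orthonormal basis.

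For any test datum, $\chi\circ\det=1$ on the support of $f$. So $\pi$ and $\pi\otimes\chi$ contribute equally to $R(\mathfrak d)$. Rankin–Selberg unfolding [Jac] gives
$$R(\mathfrak d)\in\mathbb C^\times\cdot L^M(1,\pi\times\pi\otimes\chi)\prod_{v\mid M}\Theta_v(f_v,\Psi_v).$$
Here the archimedean integral is positive, because the weight two Whittaker function is supported on elements of positive determinant. The partial $L$-value is finite since $\pi\not\cong\pi\otimes\chi$, and it is non-zero by [Sha]. It remains to make each $\Theta_v$ non-zero.

*The primes in $S$.* Let $W_0$ be the characteristic function of $1+v^k\mathbb Z_v$ in the Kirillov model of $\pi_v$, with $k$ large. The orthogonal projector onto $W_0$ is $\pi_v(\mu)$ for a smooth compactly supported measure $\mu$ on the mirabolic subgroup. Indeed, a twisted average over a compact subgroup of $N$ cuts off the support, and we then average over $\operatorname{diag}(1+v^k\mathbb Z_v,1)$.

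Let $\bar n\ne1$ be a lower unipotent element fixing $W_0$, and put $f=\mu*\delta_{\bar n}*\mu$, where $\delta_{\bar n}$ is the point mass. Then $f$ is a locally constant function, compactly supported where $\gamma_{21}\ne0$ and $\det\gamma$ is a norm. Moreover $\pi_v(f)=\pi_v(\mu)$.

Let $\Psi$ be the characteristic function of a small invariant neighbourhood of $\mathbb Z_v^\times\xi_0$. Then $\Theta_v(f,\Psi)$ is a positive multiple of $\int|W_0(y)|^2\chi(y)\,d^\times y\ne0$. By linearity we may replace $f$ by a $\mathbb Q$-valued function supported in the same set. The pair $(f,\Psi)$ is cyclic, and Lemma 3.2 provides a matching $\varphi_v$.

*The primes $\ell=\ell_i$.* We have the equivariance
$$Z(gW,gW',g\Psi)=\chi(\det g)\,|\det g|^{-1}Z(W,W',\Psi).\tag{6.1}$$
Since $f^w$ is invariant under conjugation by $w$, this gives $\Theta_\ell(f^w,\Psi^w)=2\,\Theta_\ell(f^w,\Psi^0)$.

Let $W_0,W_1$ be an orthonormal basis of $\pi_\ell^I$ with $W_0$ spherical. These vectors generate non-isomorphic irreducible representations of $\mathrm{GL}_2(\mathbb Z_\ell)$. So $Z(\cdot,\cdot,\Psi^0)$ is diagonal in this basis, with entries $z_0,z_1$ say. The unramified computation gives $z_0\ne0$.

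The involution $w$ of $\pi_\ell^I$ has diagonal entries $b$ and $-b$, where $b=a_\ell/(\ell+1)$ satisfies $0<|b|<1$. Therefore $\Theta_\ell(f^w,\Psi^0)$ is a positive multiple of $b(z_0-z_1)$.

For every $\Psi$ we have $Z(W_0,W_0,\Psi)=z_0\int\Psi$. To see this, average $\Psi$ over $\mathrm{GL}_2(\mathbb Z_\ell)$ and check the formula on dilates of $\Psi^0$. Combining this with (6.1) gives
$$b^2z_0+(1-b^2)z_1=Z(wW_0,wW_0,\Psi^0)=-z_0 .$$
Hence $b(z_0-z_1)=2bz_0/(1-b^2)\ne0$. ∎

### 6.3. Proof of Theorem A

By Propositions 6.2 and 6.3, there are test data with $P(\mathfrak d_1)\ne0$ and $R(\mathfrak d_2)\ne0$. Let $c_1,c_2$ be the classes given by Corollary 5.2, so that $r(c_2)\neq0$. For all but at most two $s\in\mathbb Q$, both $P(\mathfrak d_1)+sP(\mathfrak d_2)$ and $r(c_1)+s\,r(c_2)$ are non-zero. For such an $s$, the class
$$c=\frac{c_1+sc_2}{P(\mathfrak d_1)+sP(\mathfrak d_2)}$$
is integral, with $\mathrm{red}(c)=\tau$ and $r(c)\ne0$. Theorem A follows from Lemmas 2.2 and 2.3. ∎

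## 7. Reciprocity and rationality

*Proof of Corollary B.* Let $\tilde c$ be a cycle with integer coefficients representing a non-zero multiple of $c$. As $c\in\mathbb L$, the element $\langle\tilde c,\mathcal P\rangle\in K^\times$ is a root of unity. After multiplying $\tilde c$ by $12$, it equals $1$. By Theorem A, there are $m$ and $\beta$ as in the statement with
$$m\,\mathbb T_{\mathfrak q}\alpha=2\beta\otimes\langle\tilde c,(F_{\mathfrak q}\times1)^*\mathcal P\rangle\qquad\text{for all }\mathfrak q\nmid m.\tag{7.1}$$
After multiplying $m$ and $\beta$ by a common factor, $A$ and $\tilde c$ have good reduction away from $m$.

The étale cycle class of $\tilde c$ gives a class in $H^1(K,H^2(A_{\overline K}\times A_{\overline K},\mathbb Z_p(2)))$. Its Künneth component in $\operatorname{End}(\rho)(1)$ maps to $\tilde c_p\in H^1(K,\mathrm{Ad}^*\rho(1))$, which is unramified away from $mp$. The classes of $\mathcal P$ and $(F_{\mathfrak q}\times1)^*\mathcal P$ in $\operatorname{End}(\rho)$ are the identity and Frobenius. Cycle classes respect products, push-forward and good reduction. Since $\langle\tilde c,\mathcal P\rangle=1$, it follows that
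$$[\mathfrak q,a](\tilde c_p)=\pm2\,a\big(\langle\tilde c,(F_{\mathfrak q}\times1)^*\mathcal P\rangle\big),$$
with a sign depending only on conventions. Absorb this sign into $\beta$, and apply $a$ to (7.1). ∎

*Proof of Corollary C.* Let $\alpha$, $m$, $\beta$ and $\tilde c$ be as in Corollary B. Let $m'$ be the product of the orders of $k_{\mathfrak q}^\times$ for $\mathfrak q\mid m$. It kills both $[\mathfrak q,a]$ and $\mathbb T_{\mathfrak q,a}$ for those primes. So (†) and Corollary B give
$$m'm\,(v\cdot\alpha)\equiv m'\,v(\tilde c_p)\,\beta\pmod{p^n}$$
for every $v\in\mathsf V$ and every $n$. Letting $n\to\infty$ and comparing (7.1) with Theorem A, we obtain
$$v\cdot\alpha=\pm\tfrac12\,v(c_p)\,\iota(\alpha).$$
Since $c\in\mathbb L$, this class is rational whenever $v$ takes rational values on $\mathbb L$. The $\Pi$-part of the cohomology vanishes outside degrees 1 and 2, so this proves the conjecture. ∎
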